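\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheoremstyle{st}{8pt}{8pt}{}{}{\bfseries}{:}{ }{}
\theoremstyle{st}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\hfill$\blacksquare$\medskip}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1:} }
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\qi}{\mathbf i}\newcommand{\qj}{\mathbf j}\newcommand{\qk}{\mathbf k}
\newcommand{\cn}{\mathbin{\lrcorner}}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathcal T}\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}\newcommand{\cA}{\mathcal A}\newcommand{\cI}{\mathcal I}
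\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\begin{center}
{\LARGE\bf The Hodge diamonds of\\[2mm] nearly K\"ahler 6-manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
{\bf Abstract.}
Verbitsky's Hodge decomposition for a compact nearly K\"ahler 6-manifold leaves two numbers undetermined, $h^{1,1}$ and $h^{2,1}$. We prove that they are subject to no restriction: every pair of non-negative integers is realized by infinitely many compact nearly K\"ahler 6-manifolds. The examples are obtained by collapsing a circle action on $S^3\times S^3$, inserting Taub--NUT spaces along a special Legendrian surface in the orbit space, and dividing by a finite group which acts freely.
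\end{quote}

{\small\tableofcontents}

\section{Introduction}

\subsection{Nearly K\"ahler 6-manifolds and their Hodge numbers}

\begin{definition}
An $SU(3)$-structure $(I,\omega,\Omega)$ on a connected 6-manifold $M$ is {\bf nearly K\"ahler} if
\[ d\omega=3\Re\Omega,\qquad d\Im\Omega=-2\omega^2 .\]
\end{definition}

Equivalently \cite{Bar}, the $G_2$-structure
\begin{equation}\label{cone}
\phi=r^2dr\wedge\omega+r^3\Re\Omega,\qquad *\phi=\tfrac12r^4\omega^2-r^3dr\wedge\Im\Omega
\end{equation}
on the cone $C(M)=\R^{>0}\times M$ is torsion-free. In particular $\Ric=5g$, so the volume of $M$ is an invariant of the structure.

\begin{theorem}[Verbitsky \cite{V}]\label{Verb}
On a compact nearly K\"ahler 6-manifold, the $(p,q)$-components of a harmonic form are harmonic. They vanish unless $p=q$ or $\{p,q\}=\{1,2\}$.
\end{theorem}

Thus the Hodge diamond is determined by
\[ h^{1,1}=h^{2,2}=b_2,\qquad h^{2,1}=h^{1,2}=b_3/2 .\]
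We determine which diamonds occur.

\subsection{Known examples}

The simply connected homogeneous examples are $S^6$, $S^3\times S^3$, $\C P^3$ and the flag manifold \cite{Bu}. Their pairs $(h^{1,1},h^{2,1})$ are $(0,0)$, $(0,1)$, $(1,0)$ and $(2,0)$. Foscolo and Haskins \cite{FH} found one inhomogeneous structure on $S^6$ and one on $S^3\times S^3$. Finite quotients of the homogeneous examples are studied in \cite{CV}. We know of no other compact examples in the literature (see \cite{FHN2} for a recent account), and these give only the four pairs above.

\subsection{Collapsing circles in geometry and physics}

A circle-invariant $G_2$-structure can be described on its 6-dimensional orbit space \cite{AS}. Physicists interpret the fixed locus as a D6-brane on a special Lagrangian submanifold, and expect the nearby geometry to be a family of Taub--NUT spaces (\cite{AW}, \cite[\S3.1]{Gu}). Our construction is based on this picture.

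The closest rigorous results are Foscolo's collapsing K3 metrics \cite{F}, the collapsing $G_2$-metrics of \cite{FHN1}, and the gluing of families of Eguchi--Hanson spaces by Joyce and Karigiannis \cite{JK}. In our setting the equation is posed on a cone, and the position of the fixed locus is one of the unknowns. We build the fixed loci of high genus by joining spheres with small necks, in the manner of Kapouleas \cite{K} and Haskins--Kapouleas \cite{HK}. For embedded special Legendrian surfaces in $S^5$, see \cite{HPO}.

\subsection{The Hodge numbers are arbitrary}

Our main result is the converse of Theorem \ref{Verb}.

\begin{theorem}\label{main}
For all integers $a,b\geq0$ there is a sequence of compact nearly K\"ahler 6-manifolds with
\[ h^{1,1}=a,\qquad h^{2,1}=b,\]
whose volumes tend to zero. If $b\leq a+1$ and $(a,b)\neq(0,1)$, they can be chosen with fundamental group $\Z/2$. If in addition $a+b$ is odd, they can instead be chosen simply connected.
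\end{theorem}

So $(b_2,b_3)$ are the Betti numbers of a compact nearly K\"ahler 6-manifold if and only if $b_3$ is even. For $b>a+1$ our examples have larger finite fundamental groups, and we do not prove that every diamond has a simply connected representative.

The orbit space of a suitable circle action on $S^3\times S^3$ is the unit tangent bundle $N$ of $S^3$. Section \ref{surf} constructs special Legendrian spheres, tori and surfaces of high genus in $N$. Sections \ref{approx}--\ref{sol} show that a nondegenerate, null-homologous special Legendrian surface is the fixed set of a circle action on a nearly K\"ahler manifold (Theorem \ref{glue}). Roughly, the components of the surface produce $H^{1,1}$ and its handles produce $H^{2,1}$. In Section \ref{hodge} we prescribe the two independently.

All Laplacians $\Delta$ are non-negative.

\section{Special Legendrian surfaces}\label{surf}

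\subsection{The circle quotient of $S^3\times S^3$}

Let $q,q'$ be unit quaternions, and let $\xi_l,\xi_l'$ be the components of $q^{-1}dq$ and $q'^{-1}dq'$. Up to constant factors, the homogeneous nearly K\"ahler structure has
\[ \omega=\sum\xi_l\xi_l',\qquad
\Im\Omega=2\xi_1\xi_2\xi_3+2\xi_1'\xi_2'\xi_3'-\sum_{\rm cyclic}(\xi_1\xi_2\xi_3'+\xi_1\xi_2'\xi_3').\]
It descends to $M_0=(S^3\times S^3)/\pm1=SO(4)$, and is preserved by left multiplication and by diagonal right multiplication. Let $K$ be the unit Killing field whose orbits are $(qe^{\qi t},q'e^{\qi t})$ (cf.\ \cite{MNS}). The map $p=q\bar q'$, $v=q\qi\bar q'$ identifies the orbit space with
\[ N=\{(p,v)\in S^3\times S^3:\ p\perp v\}\cong S^3\times S^2 .\]
Right multiplication by $\qj$ is an involution $\iota$ of $M_0$. It reverses $K$ and acts on $N$ by $(p,v)\mapsto(p,-v)$. Define a character $\sgn$ of $SO(4)\times\langle\iota\rangle$ by $\gamma_*K=\sgn(\gamma)K$, and call $\gamma$ {\bf reversing} if $\sgn\gamma=-1$. Then $\gamma$ acts by $\sgn\gamma$ on $H_2(N)=\Z$ and on the orientation of $N$.

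The forms $\alpha=K\cn\omega$ and $\beta=-3K\cn\Im\Omega$ descend to $N$, and
\begin{equation}\label{ab}
d\alpha+i\beta=-3K\cn\Omega,\qquad d\beta=-12\,\alpha\wedge\omega .
\end{equation}
Thus $d\alpha+i\beta$ is a complex symplectic form on $\ker\alpha\cong\{K,IK\}^\perp$.

The components of $dp$ and $dv$ in the plane $\{p,v\}^\perp$ are $(\xi_2-\xi_2',\xi_3-\xi_3')$ and $(\xi_3+\xi_3',-\xi_2-\xi_2')$. Let $A_p$ and $A_v$ be the corresponding area forms. Substitution gives, up to constant factors,
\[ \alpha=\langle v,dp\rangle,\qquad \beta=3A_p-A_v .\]

\begin{definition}
A closed embedded surface $\Sigma\subset N$ is {\bf special Legendrian} if $\alpha|_\Sigma=\beta|_\Sigma=0$.
\end{definition}

The tangent planes of $\Sigma$ are then complex lines in $\ker\alpha$, which give $\Sigma$ a metric and an orientation. A surface in $S^3$ with unit normal $v$ satisfies the two equations exactly when its shape operator has determinant $3$.

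\begin{claim}\label{jac}
Let $X$ be a contact vector field with $\alpha(X)=f$. On a special Legendrian surface, $(\Lie_X\beta)|_\Sigma=(\Delta f-12f)\,\omega|_\Sigma$.
\end{claim}

\pf On $\ker\alpha$ the $(1,0)$-form $X\cn(d\alpha+i\beta)$ has real part $-df$. Hence $(X\cn\beta)|_\Sigma=-*df$. Apply Cartan's formula and \eqref{ab}. \epf

\begin{definition}
Solutions of $\Delta f=12f$ on $\Sigma$ are called {\bf Jacobi fields}. Let $\Gamma\subset SO(4)\times\langle\iota\rangle$ preserve $\Sigma$. A function is {\bf equivariant} if $f\circ\gamma=\sgn(\gamma)f$ for all $\gamma\in\Gamma$. We call $\Sigma$ {\bf $\Gamma$-nondegenerate} if it has no non-zero equivariant Jacobi field.
\end{definition}

Throughout, $D\subset SO(4)$ is the group of order four generated by conjugation by $\qi$ and by $\qj$. It fixes $1\in S^3$ and no non-zero tangent vector at $1$.

\subsection{Spheres and tori}\label{spheres}

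The sphere of radius $\pi/6$ about $c\in S^3$, with its outward or inward normal, gives a special Legendrian sphere $S^+(c)$ or $S^-(c)=\iota S^+(c)$. Each generates $H_2(N)$.

A point $(p,v)$ lies on exactly one sphere of each sign. The two centres depend smoothly on $(p,v)$ and are at distance $\pi/3$. Therefore, for some $c_0>0$,
\begin{equation}\label{dist}
\begin{aligned}
\operatorname{dist}(S^+(c),S^+(c'))&\geq c_0\,d(c,c'),\\
\operatorname{dist}(S^+(c),S^-(c'))&\geq c_0\,|d(c,c')-\pi/3| .
\end{aligned}
\end{equation}
By symmetry $S^\pm(c)$ is round. Moving $c$ gives the first spherical harmonics as Jacobi fields, so the space of Jacobi fields is $T_cS^3$. Hence $S^\pm(c)$ is nondegenerate for any subgroup of $SO(4)$ which fixes $c$ and no non-zero tangent vector there.

For a great circle $C$, the torus $T(C)=\{(p,v):p\in C,\ v\perp C\}$ is special Legendrian. It meets $S^\pm(c)$ only if $d(c,C)=\pi/6$. From now on $C=\{e^{\qj x}\}$, and we write $\R^4=\C^2$ with $C=\{z_2=0\}$.

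\begin{proposition}\label{tori}
For every large $l\in4\Z$ there is a special Legendrian torus $T_l$ with the following properties.
\begin{description}
\item[(i)] The tori $T_l$ and $\iota T_l$, for all these $l$, are pairwise disjoint. As $l\to\infty$ they become $C^1$-close to covers of $T(C)$.
\item[(ii)] $T_l$ is preserved by $D$ and by all rotations $(z_1,z_2)\mapsto(e^{2\pi i/l}z_1,e^{iy}z_2)$.
\item[(iii)] $T_l$ is $D$-nondegenerate.
\end{description}
\end{proposition}

\pf For small $A$ put
\[ R=A\cos2s,\qquad x(s)=\int_0^s\frac{\sqrt{1-R^2-R'^2}}{1-R^2}\,ds,\]
and $p(s,y)=(\sqrt{1-R^2}\,e^{ix},Re^{iy})$. Let $v$ be the unit normal close to $(0,e^{iy})$; it is smooth across $R=0$. The map $(p,v)$ is an immersion, close to the parametrization of $T(C)$ obtained at $A=0$. Where $R\neq0$, the metric induced by $p$ is $ds^2+R^2dy^2$, of curvature $4$. So the shape operator has determinant $3$, and $\alpha$, $\beta$ vanish on the surface.

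When $s$ increases by $\pi$, the angle $x$ increases by
\[ P(A)=\pi\bigl(1-\tfrac34A^2+O(A^4)\bigr).\]
Choose $A>0$ with $P(A)=2\pi(l/2-1)/l$. Since $l/2-1$ is odd and prime to $l$, the surface closes up after exactly $l$ periods. This defines $T_l$ and gives (ii).

A point $(p,v)$ determines $y$, $R$, $R'$ and $x \bmod 2\pi$. It therefore determines $|A|$ and $s\bmod l\pi$, so the $T_l$ are embedded and disjoint. The involution $\iota$ replaces $A$ by $-A$. A common point of $T_l$ and $\iota T_l$ would make an odd multiple of $P(A)/2$ a multiple of $2\pi$, which is impossible because $l/2-1$ is odd. This proves (i).

On the flat torus $T(C)$, rotations give the Jacobi fields $e^{i(x\pm y)}$, and variation of $A$ gives $e^{2ix}$. Hence $|\partial_y|^2=1/9$ there. A $D$-invariant Jacobi field on $T_l$ has only even Fourier modes in $y$. On the non-zero even modes $\Delta\geq36-o(1)$, so the field is independent of $y$. It is an even solution of a second order equation in $s$, hence a multiple of the Jacobi field $f$ obtained by varying $A$. But $f(s+l\pi)-f(s)=lP'(A)\,\alpha(\partial_x)$, which is not identically zero. So $f$ is not a function on $T_l$, and (iii) follows. \epf

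\subsection{Networks of spheres}

Write $[u,v]\in SO(4)$ for the map $p\mapsto e^{\qi u}pe^{\qj v}$. Then $[\pi,\pi]=1$, and $[u,v]$ moves the point $1$ a distance $\arccos(\cos u\cos v)$. Conjugation by $D$ changes the signs of $u$ and $v$ independently.

Fix $u_0\in\pi\Q$ and $v_*\notin\pi\Q$ with $\sin 2u_0\neq0$ and $\cos u_0\cos v_*=1/2$. Consider a sequence of integers $n\to\infty$ and angles $v_0\in\pi\Q$ with $|v_0-v_*|\leq{\rm const}\cdot n^{-2}$. Put
\[ \gamma_\pm=\iota\,[u_0,\pm v_0],\qquad \Lambda=\langle\gamma_+,\gamma_-\rangle,\qquad\Gamma=\Lambda\rtimes D .\]
The finite group $\Lambda$ acts simply transitively on the orbit of $S=S^+(1)$. The four spheres $\gamma_\pm^{\pm1}S$ almost touch $S$, and we call them its {\bf neighbours}.

\begin{proposition}\label{net}
Suppose that all other spheres of $\Lambda S$ are at distance at least ${\rm const}/n$ from $S$. Then for large $n$ there is a connected, $\Gamma$-invariant, $\Gamma$-nondegenerate special Legendrian surface, obtained from $\Lambda S$ by joining each pair of neighbours with a small neck. It lies within $o(1/n)$ of $\Lambda S$ and has Euler characteristic $-2|\Lambda|$.
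\end{proposition}

\pf {\bf Step 1:} The group $D$ permutes the neighbours of $S$ simply transitively. A reversing involution $\varsigma\in\Gamma$ exchanges $S$ and $\gamma_+S$. The Reeb flow of $\alpha$ is the geodesic flow, up to speed, and in its local orbit space these two spheres become transverse Lagrangian surfaces. The equivariant Darboux theorem gives coordinates $(z,w,t)\in\C^2\times\R$, depending smoothly on $v_0$, in which
\[ \alpha=dt-\Re(w\,dz),\qquad \beta=\Im(dz\wedge dw)+O(|z|+|w|+|t|+|\delta|),\]
\[ S=\{w=0,\ t=0\},\quad\gamma_+S=\{z=0,\ t=\delta\},\quad\varsigma(z,w,t)=(w,z,\delta-t+\Re zw).\]
The gap $\delta$ is comparable to $v_0-v_*$, so $0<|\delta|\leq{\rm const}\cdot n^{-2}$.

\step2 The operator $\Delta-12$ is invertible on $D$-invariant functions on $S$. So there is a $D$-invariant Jacobi field $H$ on $S$ minus the four marked points, with $H=\log|z|+c+O(|z|+|\delta|)$. Let $\nu\neq0$ be the small solution of
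\[ \delta=\nu(\log|\nu|+2c-1).\]
The neck $\{zw=\nu,\ t=\nu(\log|z|+c)\}$ is then Legendrian and $\varsigma$-invariant.

Put $R=|\nu|^{1/3}$. Use this neck for $|w|\leq|z|\leq R$. For $|z|\geq 2R$ use the graph of $\nu H$ in a fixed $D$-equivariant 1-jet neighbourhood of $S$. In between, the two generating functions differ by $O(|\nu|R+\nu^2R^{-2})=O(|\nu|^{4/3})$, and we interpolate. Extending by $\Gamma$ gives an immersed Legendrian surface $\Sigma_\nu$.

Let $\rho=|z|+|w|$ on the necks, with $\rho\sim1$ elsewhere. We take H\"older norms in the metric $\rho^{-2}g$. Let $\vartheta$ be the ratio of $\beta|_{\Sigma_\nu}$ to the area form. On the outer part, Claim \ref{jac} gives $\vartheta=O(\nu^2\rho^{-4})$. On the neck, $\Im(dz\wedge dw)$ vanishes and $|dw/dz|=|\nu|/|z|^2$. The coefficient of $dz\wedge d\bar z$ in $\beta$ is $O(|w|+|t|)$, because $\beta|_S=0$. Hence $\vartheta=O(|\nu|/\rho)$ there. The same bounds hold for derivatives, so
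\begin{equation}\label{phase}
\|\rho^2\vartheta\|_{C^{0,1/2}}=O(|\nu|^{4/3}).
\end{equation}

\step3 We claim that equivariant functions satisfy
\begin{equation}\label{lin}
\|f\|_{C^{2,1/2}}\leq C\log^2|\nu|\;\|\rho^2(\Delta-12)f\|_{C^{0,1/2}} .
\end{equation}
Integrate over $S$ with its four half-necks, and put $\|f\|_1^2=\int|df|^2+f^2$. In the metric $\rho^{-2}g$ the half-necks are cylinders of length $O(|\log|\nu||)$. The mean of $f$ on the circle of radius $\rho$ is at most $C|\log\rho|^{1/2}\|f\|_1$. Therefore
\[ \int_{\rho<r}f^2\leq Cr^2|\log r|\,\|f\|_1^2,\qquad \int\rho^{-2}|f|\leq C\,\bigl|\log|\nu|\bigr|^{3/2}\|f\|_1 .\]

Suppose that $\|f\|_1=1$ along a sequence, while $(\Delta-12)f\to0$ in the dual norm. A weak limit is a $D$-invariant Jacobi field of finite energy on the punctured sphere. It extends across the punctures, and so vanishes. The first inequality gives $\int f^2\to0$, and the equation then gives $\int|df|^2\to0$, a contradiction. Thus $\Delta-12$ is uniformly invertible in the energy norm. The second inequality and interior estimates on the cylinders give \eqref{lin}.

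\step4 The normal exponential map and Moser's argument give an equivariant 1-jet neighbourhood of $\Sigma_\nu$. The dilation $(z,w,t)\mapsto(z/\rho,w/\rho,t/\rho^2)$ makes all the local data uniformly bounded. Since $\rho^2\geq|\nu|$, the equation $\beta=0$ on the graph of $f$ takes the form
\[ \rho^2\vartheta+\rho^2(\Delta-12)f+O(|\nu|^{1/3}\|f\|)+O(\|f\|^2/|\nu|)=0,\]
with the corresponding Lipschitz bounds. By \eqref{phase} and \eqref{lin}, the contraction principle solves it in the ball $\|f\|_{C^{2,1/2}}\leq|\nu|^{5/4}$. The solution is smooth. Its linearization differs from $\rho^2(\Delta-12)$ by $O(|\nu|^{1/4})$, so it is nondegenerate.

\step5 The part of the solution belonging to a given sphere lies within $O(|\nu|^{1/2})=o(1/n)$ of that sphere. So the parts belonging to non-neighbouring spheres are disjoint. Two neighbouring parts meet only along their common neck circle, by construction. Hence the surface is embedded. It is connected because $\gamma_\pm$ generate $\Lambda$, and it has $|\Lambda|$ spheres and $2|\Lambda|$ necks. \epf

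\section{Inserting Taub--NUT spaces}\label{approx}

\subsection{The gluing theorem}

\begin{theorem}\label{glue}
Let $\Gamma\subset SO(4)\times\langle\iota\rangle$ be finite, and let $G\subset\Gamma$ act freely on $N$. Let $\Sigma\subset N$ be a non-empty, $\Gamma$-invariant, $\Gamma$-nondegenerate special Legendrian surface, with $[\Sigma/G]=0$ in $H_2(N/G,\Z)$. Then there is a sequence of compact simply connected nearly K\"ahler 6-manifolds $M$, with volumes tending to zero, which carry the following actions by automorphisms.
\begin{description}
\item[(i)] A circle action with orbit space $N$ and fixed set $\Sigma$, free away from $\Sigma$.
\item[(ii)] An action of $G$ which covers its action on $N$, and preserves or reverses the circle action according to $\sgn$.
\end{description}
\end{theorem}

The proof occupies Sections \ref{approx}--\ref{sol}.

We work on cones. A tensor has {\bf weight} $m$ if $\Lie_E$ multiplies it by $m$, where $E=r\partial_r$. Such a tensor is determined by its values at $r=1$, and all norms are taken there.

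Let $\theta_0$ be the metric connection form of $M_0\to N$, and $F_0=d\theta_0$. The form \eqref{cone} of $M_0$ is
\[ \phi_0=\theta_0\wedge\varpi+P_0,\qquad \varpi=K\cn\phi_0=-\tfrac13d(r^3\alpha),\]
where $\varpi$ and $P_0$ are forms on $C(N)$, and $\varpi$ is symplectic.

The Legendrian neighbourhood theorem identifies a neighbourhood of $\Sigma$, the {\bf tube}, with a neighbourhood of the zero section in the 1-jet bundle of $\Sigma$. We choose this identification to preserve $\alpha$, to be equivariant, and to have fibres orthogonal to $\Sigma$. Subtracting an exact form from $r^3\alpha/3$ gives a form $\lambda$ of weight $3$ on $C(N)$ such that
\[ \varpi=-d\lambda,\qquad \lambda=r^2\sum x_ie^i\ \text{ on the tube}.\]
Here $e^i$ is a local oriented orthonormal coframe of weight $1$ on $L=C(\Sigma)$, and the $x_i$ are the corresponding linear coordinates on the fibres. So the tube is a ball bundle in $T^*L|_\Sigma$. Let $Dx_i$ be the covariant differentials for the Levi-Civita connection of $L$.

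The horizontal lift of $TL$ is calibrated by $\phi_0$. Hence, at points of $L$,
\begin{equation}\label{P0}
\varpi=r^2\sum e^i\wedge Dx_i,\qquad P_0=e^{123}-r^2\sum_{\rm cyclic}e^i\wedge Dx_j\wedge Dx_k .
\end{equation}

\subsection{The Taub--NUT space}

Let $\T=\C^2$, with the Hopf map $x:\T\to\R^3$. Let $K$ generate the circle action with period $4\pi\eps$, and let $\theta$ be the $U(2)$-invariant connection form. Then $d\theta=\eps\sigma$, where $\sigma$ is the area form of the unit sphere. Put
\[ h=1+\eps/|x|,\qquad\rho=|x|+\eps .\]
The Taub--NUT metric $h|dx|^2+h^{-1}\theta^2$ is smooth and hyperk\"ahler, with curvature $O(\eps\rho^{-3})$. Its K\"ahler forms are $\omega_i=\theta\wedge dx_i+h\,dx_j\wedge dx_k$. The forms
\[ \mu_i=-x_i\theta+\eps|x|^{-1}(x\times dx)_i \]
are the standard primitives of the flat K\"ahler forms of $\C^2$. So they are smooth, and $d\mu_i=\omega_i-dx_j\wedge dx_k$. Finally,
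\[ \Theta=d(\theta/h) \]
is smooth, closed and anti-self-dual, with $|\Theta|=O(\eps\rho^{-2})$ and $\int_\T|\Theta|^2=16\pi^2\eps^2$.

\subsection{The manifolds $M_\eps$}

The orientation sheaf of $N/G$ is $\Z^{\sgn}$. Since $[\Sigma/G]=0$, duality gives a class in $H^2((N\setminus\Sigma)/G,\Z^{\sgn})$ equal to $1$ on each normal sphere of $\Sigma$. It defines a circle bundle over $N\setminus\Sigma$, with an action of $G$ as in Theorem \ref{glue}(ii). Let $c_1$ be its real Euler class.

The map $\gamma\mapsto\sgn(\gamma)\gamma^*c_1-c_1$ is a homomorphism from $\Gamma$ to $H^2(N,\R)$, hence zero. So $4\pi c_1$ is represented by a form $F_1$ with $\gamma^*F_1=\sgn(\gamma)F_1$. We may assume that near $\Sigma$ it is the global angular form extending $\sigma$, plus a smooth closed form.

Tensor this bundle with the $k$-th power of $M_0\to N$. Define $\eps$ so that $4\pi\eps k$ is the length of the orbits in $M_0$. The product has a $G$-equivariant connection $\theta_\eps$, of period $4\pi\eps$, with
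\[ d\theta_\eps=F_0+\eps F_1 .\]

Over the punctured tube this bundle has degree one on the normal spheres. So it is the complement of the zero section in a $\T$-bundle over $\Sigma$ with group $U(2)$. Adding the zero section gives a closed manifold $M_\eps$. It is simply connected, because the orbit space is simply connected and the circle has fixed points.

A $U(2)$-connection inducing the Levi-Civita connection extends forms on the fibre $\T$ to forms on the total space; we denote the extension by a hat. The form $d\theta_\eps-d\hat\theta$ is smooth across $\Sigma$. After adjusting the central part of the connection and passing to radial gauge,
\[ \theta_\eps=\hat\theta+B,\]
where $B$ is a smooth 1-form on the tube in $N$ which vanishes at points of $\Sigma$. Both $B$ and the curvature of the connection are bounded independently of $\eps$, the central part being measured in units of $K$.

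As $N\setminus\Sigma$ is simply connected, each $\gamma\in\Gamma$ lifts to a map multiplying $\theta_\eps$ by $\sgn\gamma$, uniquely up to the circle action. The construction near $\Sigma$ is canonical, so these lifts are smooth on $M_\eps$. They form a compact group $\tilde\Gamma$, containing the circle and $G$. {\it From now on all tensors are $\tilde\Gamma$-invariant, and every linear construction is averaged over $\tilde\Gamma$.}

Extend $\rho=|x|+\eps$ to a smooth function comparable to $1$ off the tube. In local coordinates $y$ on $\Sigma$, a tensor $U$ on the tube is a $y$-dependent tensor on $\T$, with coefficients in the algebra generated by the $e^i$. For a family of tensors depending on $\eps$, we write $U=O(m)$ if
\begin{equation}\label{O}
|\partial_y^{\,i}(\rho\nabla^\T)^lU|\leq C_{i,l,\delta}\,\eps^{-\delta}m\qquad\text{for all } i,l\geq0\text{ and all }\delta>0 .
\end{equation}
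Off the tube we use ordinary derivatives of components. Note that this convention absorbs powers of $\log\eps$. In these terms,
\begin{equation}\label{dsplit}
d=d_\Sigma+d_\T+O(\rho)\nabla+O(1).
\end{equation}
The extra terms come from the connection, whose vertical vector fields have length $O(\rho)$, from its curvature, and from the weight.

\subsection{An almost torsion-free $G_2$-structure}

Fix a cut-off function $\kappa(|x|)$, supported in the tube and equal to $1$ near $\Sigma$. Put
\begin{equation}\label{phieps}
\begin{aligned}
Q&=\kappa\,r^2|x|^{-1}\sum e^i\wedge(x\times Dx)_i,\\
\phi_\eps&=\theta_\eps\wedge\varpi+P_0+\eps(F_1\wedge\lambda+dQ).
\end{aligned}
\end{equation}
For a closed $G_2$-structure $\phi$, write $\tau(\phi)=d^*\phi$. This form lies in $\Lambda^2_{14}$, and it vanishes exactly when $\phi$ is torsion-free \cite{Br}. Away from $\Sigma$ we identify invariant tensors on $M_\eps$ and on $M_0$ by matching $\theta_\eps$ with $\theta_0$.

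\begin{proposition}\label{app}
For small $\eps$, the form $\phi_\eps$ is a smooth closed $G_2$-structure of weight $3$ on $C(M_\eps)$. The following estimates hold, without the factor $\eps^{-\delta}$ of \eqref{O}.
\begin{description}
\item[(i)] On the tube, $\phi_\eps=e^{123}-r^2\sum e^i\wedge\hat\omega_i+O(\rho)$.
\item[(ii)] Where $|x|\geq\eps$, $\ \phi_\eps=\phi_0+O(\eps/\rho)$ and $d\theta_\eps=d\theta_0+O(\eps/\rho^2)$.
\item[(iii)] $\tau(\phi_\eps)=O(\eps/\rho)$.
\end{description}
\end{proposition}

\pf We have $\phi_\eps=d(\theta_\eps\wedge\lambda+\eps Q)+(P_0-F_0\wedge\lambda)$. The second term is a smooth closed form on $C(N)$. Near $\Sigma$,
\[ \theta_\eps\wedge\lambda+\eps Q=r^2\sum e^i\wedge\hat\mu_i+B\wedge\lambda ,\]
which is smooth. So $\phi_\eps$ is smooth and closed. Since $\mu_i=O(\rho)$, (i) follows from \eqref{P0} and \eqref{dsplit}. Part (ii) is immediate from \eqref{phieps}. Together they show that $\phi_\eps$ is a $G_2$-structure.

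The model in (i) is the torsion-free structure of $\R^3\times\T$, so $\tau(\phi_\eps)=O(1)$ on the tube. This proves (iii) for $|x|\leq2\eps$, and (ii) proves it where $\rho\sim1$.

In the remaining region, put $s=\eps/|x|\in[0,1]$ and use the coframe $\theta_\eps,e^i,Dx_i$. The components of $\phi_\eps$, and the structure equations multiplied by $|x|$, are smooth functions of $y$, $x/|x|$, $|x|$ and $s$. The same is then true of $|x|\tau(\phi_\eps)$. It vanishes at $s=0$, where we recover $\phi_0$, and at $|x|=0$, where we recover $\R^3\times\T$. So it is $s|x|=\eps$ times a smooth function. \epf

\section{The linearized equation}

\subsection{An underdetermined system}

A {\bf triple} $Y=(\chi,V,\xi)$ consists of a closed 3-form of weight $3$, a vector field of weight $-2$, and a 1-form of weight $1$. It has {\bf size} $O(m)$ if $\chi,\xi=O(m)$ and $V=O(m/\rho)$. We shall solve
\begin{equation}\label{F}
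\cF(Y):=\tau(\phi)+V\cn\phi+d\xi=0,\qquad\phi=\phi_\eps+\chi .
\end{equation}
The auxiliary terms turn out to vanish (Proposition \ref{aux}). Let $\cL_Y$ be the derivative of $\cF$ at $Y$. Let $\cL$ be its derivative at zero, and $\cL^0$ the corresponding operator for $\phi_0$ on $C(M_0)$.

The derivative of $\phi\mapsto*\phi$ is $*(\frac43\pi_1+\pi_7-\pi_{27})$ (\cite{Br}, \cite{J}). Write $\pi_1\chi=f\phi$ and $\pi_7\chi=*(\zeta\wedge\phi)$. Modulo $\Lambda^2_7$ and terms bilinear in $\tau$ and $\chi$, the form $d^*(f\phi)$ vanishes and $d^*\pi_7\chi=d\zeta$. To the same accuracy, the derivative of $\tau$ is therefore $-d^*\chi+2d\zeta$.

For a 2-form $\eta$ of weight $3$, take $\chi=-d\eta$ and $\xi=d^*\eta-2\zeta$, and choose $V$ to cancel the terms in $\Lambda^2_7$. This gives a triple $\cI\eta$ with
\begin{equation}\label{lap}
\cL_Y\cI\eta=\Delta\eta+W(d\eta).
\end{equation}
Here $\Delta$ is the Hodge Laplacian of $\phi$. The bundle map $W$ is linear in $\tau(\phi)$ and in the vector field component of $Y$.

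\subsection{The two model operators}

We use the following theorem of Moroianu and Semmelmann \cite{MS}: the homogeneous $S^3\times S^3$ has no non-zero coclosed primitive $(1,1)$-form with Laplace eigenvalue $12$.

\begin{lemma}\label{bulk}
For every 2-form $\Phi$ of weight $1$ on $C(M_0)$, the equation $\cL^0Y=\Phi$ has a solution $Y=\cI\eta+Y'$ depending linearly on $\Phi$. Here $Y'$ lies in a fixed finite-dimensional space of smooth triples, and $\|\eta\|_{W^{2,p}}+|Y'|\leq C_p\|\Phi\|_{L^p}$ for $1<p<\infty$.
\end{lemma}

\pf By \eqref{lap} and ellipticity, it suffices to show that the image of $\cL^0$ has no annihilator. An annihilator is a form $\psi$ of weight $-4$ with
\[ \psi\in\Lambda^2_{14},\qquad d^*\psi=0,\qquad\Delta\psi=0 .\]
For a coclosed $p$-form $\zeta$ on the link,
\[ \Delta(r^m\zeta)=r^{m-2}\bigl(\Delta\zeta-m(m+5-2p)\zeta\bigr).\]
On a cone $\Delta(E\cn\psi)=E\cn\Delta\psi+2d^*\psi$. So $E\cn\psi=r^{-4}\zeta$, where $\zeta$ is a coclosed 1-form on $M_0$ with $\Delta\zeta=4\zeta$. Since $\Ric=5g$, Bochner's formula gives $\zeta=0$. Then $\psi=r^{-4}\psi_0$, where $\psi_0$ is a coclosed primitive $(1,1)$-form with $\Delta\psi_0=12\psi_0$. Hence $\psi=0$. \epf

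\begin{lemma}\label{fibre}
Let $\Phi$ be a 2-form on $\R^3\times\T$, invariant under translations and the circle, with $\int_\T\langle\Phi,\Theta\rangle=0$. Suppose $|(\rho\nabla)^l\Phi|\leq C_l\rho^{-2-\delta}$ for all $l$, where $0<\delta<1$. Then $\Delta\eta=\Phi$ has a unique invariant solution with $|(\rho\nabla)^l\eta|\leq C_l'\rho^{-\delta}$ and $\int_\T\rho^{-2}\langle\eta,\Theta\rangle=0$. The constants $C_l'$ do not depend on $\eps$.
\end{lemma}

\pf By scaling take $\eps=1$. A direct calculation gives $\Delta\rho^{-\delta}\geq\delta(1-\delta)\rho^{-2-\delta}$. By the maximum principle and Schauder estimates, $\nabla^*\nabla$ is an isomorphism between the H\"older spaces of invariant tensors with weights $\rho^{-\delta}$ and $\rho^{-2-\delta}$.

On functions, 1-forms and self-dual forms of $\T$ we have $\Delta=\nabla^*\nabla$. On anti-self-dual forms the difference is $O(\rho^{-3})$, so $\Delta$ is Fredholm of index zero. If $\eta$ is in its kernel, then $d^*\eta$ is a decaying harmonic 1-form and vanishes. So $\eta$ is closed, and $\eta=\theta\wedge df-h*_{\R^3}df$ for an invariant function $f$. Closedness says that $hf$ is harmonic on $\R^3\setminus0$. As $f$ is bounded near $0$ and grows sublinearly, it is a combination of $1$ and $1/h$.

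Thus the kernel is $\R\Theta$. The image is orthogonal to $\Theta$ and has codimension one, which proves the lemma. \epf

\subsection{An approximate right inverse}

\begin{proposition}\label{inv}
There is a linear operator $\cA$ which takes 2-forms $\Phi=O(1/\rho)$ of weight $1$ to triples of size $O(1)$, with
\[ \Phi-\cL\cA\Phi=O(\eps^{1/2}/\rho).\]
\end{proposition}

\pf {\bf Step 1:} We first reduce the error to $O(\eps/\rho^2)$. The part of $\Phi$ supported in $|x|\leq2\eps$ already has this size. Regard the rest as a form on $C(M_0)$, and solve by Lemma \ref{bulk}.

Let $Z$ denote any product of the vector fields $\partial_y$, $x_i\partial_{x_j}$ and $\eps\partial_{x_j}$, cut off to the tube, and of fields supported away from $\Sigma$. For $p>3$ close to $3$, the $L^p$ norm of $Z\Phi$ is at most an arbitrarily small power of $1/\eps$. The commutator of each of these fields with $\Delta$ is a second order operator with bounded coefficients. By induction, $Z\eta$ satisfies the same bound in $W^{2,p}$. Sobolev embedding, in $y$ and in the three variables $x$ separately, then bounds $Z\nabla\eta$ pointwise. So we obtain a solution $(d\eta_0,V,\xi)$ of size $O(1)$, with $\eta_0$ and $\nabla\eta_0$ both $O(1)$.

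Define a horizontal vector field $X$ by $X\cn\varpi=K\cn\eta_0$, and replace $\eta_0$ by $\eta_0+X\cn\phi_0$. This adds $\Lie_X\phi_0=O(1)$ to $d\eta_0$, and does not change the value of $\cL^0$. Now $K\cn\eta_0=0$, so $d\eta_0$ is a smooth closed form on $C(N)$, and we pull it back to $C(M_\eps)$. Cut off $V$ and $\xi$ in $|x|\leq2\eps$ and transfer them as well. By Proposition \ref{app}(ii), the remaining error is $\Phi_1=O(\eps/\rho^2)$.

\step2 Next we move the surface. For a 2-form $\Phi$ define a function on $\Sigma$ by
\[ \Pi(\Phi)=\eps^{-2}\int_\T\kappa\,\langle\Phi,\Theta\rangle .\]
It is equivariant. It is $O(1)$ if $\Phi=O(\eps/\rho^2)$ or $\Phi=O(1/\rho)$.

Let $f=O(1)$ be an equivariant function on $\Sigma$. Extend it to $N$ by a fixed linear operator. Let $X$ be the horizontal lift of the weight zero Hamiltonian field on $C(N)$ which covers the contact field of $f$. Then $\chi_f=\Lie_X\phi_0$ is a smooth closed form on $C(N)$, because $K\cn\chi_f=\Lie_X\varpi=0$. We identify it with the triple $(\chi_f,0,0)$. Since $\cL^0\chi_f=0$, we have $\cL\chi_f=O(\eps/\rho^2)$. We claim that
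\begin{equation}\label{pair}
\Pi(\cL\chi_f)=\pm\tfrac{16\pi^2}{3}(\Delta-12)f+O(\eps^{1/2}).
\end{equation}

Freeze the coefficients of $\chi_f$ at a point of $\Sigma$. Let $\Psi$ be the variation of $*\phi$ which this constant form produces on $\R^3\times\T$. On the fibre over that point, $\cL\chi_f+*d\Psi$ is $O(1)$ by Proposition \ref{app}(i), and it is also $O(\eps/\rho^2)$. Hence it is $O(\eps^{1/2}/\rho)$, and contributes $O(\eps^{1/2})$ to $\Pi$. Dropping $\kappa$ from the integral costs only $O(\eps)$.

Let $e^{123}\wedge\psi$ be the part of $\Psi$ containing $e^{123}$. By Stokes' theorem,
\[ \int_\T\langle*d\Psi,\Theta\rangle=\pm\lim_{R\to\infty}\int_{|x|=R}\psi\wedge\Theta=\pm16\pi^2\eps^2\lim_{|x|\to\infty}\psi(K).\]
At infinity $\Psi$ tends to the frozen value of $\Lie_X(*\phi_0)$. So, up to sign, the last limit is the coefficient of $e^{123}$ in $\Lie_X(K\cn*\phi_0)|_L$. By \eqref{cone},
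\[ K\cn*\phi_0=r^4\alpha\wedge\omega-\tfrac13r^3dr\wedge\beta .\]
Claim \ref{jac} now gives \eqref{pair}.

As $\Sigma$ is nondegenerate, $\Delta-12$ is invertible on equivariant functions. We can therefore choose $f=O(1)$, linear in $\Phi_1$, so that
\[ \Phi_2=\Phi_1-\cL\chi_f=O(\eps/\rho^2),\qquad\Pi(\Phi_2)=O(\eps^{1/2}).\]

\step3 Finally we solve along the fibres. Subtracting from $\Phi_2$ a term $O(\eps^{1/2})\hat\Theta=O(\eps^{1/2}/\rho)$ makes $\kappa\Phi_2$ orthogonal to $\Theta$ on every fibre. Apply Lemma \ref{fibre} on each fibre, with $\delta$ arbitrarily small. The solution does not depend on $\delta$, and derivatives in $y$ commute with the solution operator. So $\eta=O(\eps)$. The triple $\cI(\kappa\eta)$ has size $O(1)$. By \eqref{lap}, \eqref{dsplit} and Proposition \ref{app},
\[ \cL\cI(\kappa\eta)=\Phi_2+O(\eps/\rho).\]
The sum of the three triples constructed in Steps 1--3 is $\cA\Phi$. \epf

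If $Y$ has size $O(\eps)$, then $\cL_Y-\cL$ takes triples of size $O(1)$ to forms which are $O(\eps/\rho)$. So Proposition \ref{inv} holds for $\cL_Y$ too.

\begin{corollary}\label{formal}
For every $m$ there is a triple $Y$ of size $O(\eps)$ with $\cF(Y)=O(\eps^m)$.
\end{corollary}

\pf We have $\cF(0)=O(\eps/\rho)$. Start from zero and iterate $Y\mapsto Y-\cA\cF(Y)$. On a triple of size $O(\eps^s)$, with $s\geq1$, the nonlinear terms are $O(\eps^{2s}/\rho)$. So each step gains a factor $\eps^{1/2}$. \epf

\subsection{An exact right inverse}

The operator $\cA$ loses derivatives along $\Sigma$. An energy estimate compensates for this. Below, $\|\cdot\|$ is the $L^2$ norm on $M_\eps$. We call a quantity {\bf subpolynomial} if it is at most $C_\delta\eps^{-\delta}$ for every $\delta>0$.

\begin{proposition}\label{exact}
Let $Y$ have size $O(\eps)$. For small $\eps$, the operator $\cL_Y$ has a linear right inverse of the form $\Phi\mapsto\cI\eta+Y'$, with
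\[ \|\eta\|\leq C\|\Phi\|,\qquad\|Y'\|_{C^l}\leq C_l\,\eps^{-l-4}\|\Phi\| .\]
\end{proposition}

\pf {\bf Step 1:} Put $\mathcal D=d+d^*$. In \eqref{lap} we have $W=O(1)$. Pair \eqref{lap} with $r^{-7}\eta$, and integrate over the compact quotient of the cone by $r\mapsto2r$. For a suitable subpolynomial $\mu$, the operator $\cL_Y\cI+\mu r^{-2}$ is coercive. The Lax--Milgram lemma gives $u$ with
\[ \cL_Y\cI u+\mu r^{-2}u=\Phi,\qquad\|\mathcal Du\|+\|u\|\leq C\|\Phi\| .\]

\step2 Up to subpolynomial factors,
\begin{equation}\label{tang}
\|\rho\nabla u\|+\|\partial_yu\|\leq\|\mathcal Du\|+\|u\| .
\end{equation}
For the first term, use the interior elliptic estimate on balls of radius comparable to $\rho$. These have bounded geometry after rescaling and unwrapping the short circle.

For the second term, localize on the tube. Since $\eps\leq\rho$, Proposition \ref{app}(i) and \eqref{dsplit} give
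\[ \mathcal D=\mathcal D_\Sigma+\mathcal D_\T+O(\rho)\nabla+O(1).\]
The first two operators are those of the product metric, and they anticommute. So $\|\mathcal D_\Sigma u\|\leq\|(\mathcal D_\Sigma+\mathcal D_\T)u\|$, and ellipticity of $\mathcal D_\Sigma$ gives \eqref{tang}.

\step3 Mollify $\mu r^{-2}u$ at scale $t$ along $\Sigma$ and at scale $t\rho$ in the other directions, using a partition of unity which is dyadic in $\rho$. Call the result $\Phi'$. By \eqref{tang} we can choose $t$, with $1/t$ subpolynomial, so that
\[ \|\mu r^{-2}u-\Phi'\|\leq\tfrac14\|\Phi\| .\]
The cells of the mollification have volume at least ${\rm const}\cdot t^6\eps^4$. Hence $\Phi'=O(\eps^{-2})$ in the sense of \eqref{O}, uniformly for $\|\Phi\|\leq1$.

Apply Proposition \ref{inv} eight times. This gives a triple $Y'$ of size $O(\eps^{-2})$ with $\cL_YY'-\Phi'=O(\eps)$. Thus
\[ \|\cL_Y(\cI u+Y')-\Phi\|\leq\tfrac12\|\Phi\|,\]
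and a Neumann series completes the proof. \epf

\section{The nearly K\"ahler structure}\label{sol}

\subsection{Solving the underdetermined system}

Take $Y$ from Corollary \ref{formal}. By \eqref{lap}, the form $\eta$ in Proposition \ref{exact} satisfies an elliptic equation. Schauder estimates at scale $\eps$ show that the right inverse maps $C^{0,1/2}$ to triples in $C^{1,1/2}\times C^{0,1/2}\times C^{1,1/2}$, with norm at most $C\eps^{-p}$. The nonlinear part of $\cF$ satisfies a quadratic Lipschitz estimate in these norms, with constant $C\eps^{-p}$. The exponent $p$ does not depend on $m$.

Fix $m$ large in terms of $p$. The contraction principle then solves \eqref{F} for all small $\eps$. The correction has the form $\cI\eta+Y'$ with $Y'$ smooth, and \eqref{F} is an elliptic equation for $\eta$. So the solution is smooth. The resulting form $\phi$ is closed, $\tilde\Gamma$-invariant and of weight $3$, and $\phi-\phi_\eps\to0$ uniformly.

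\subsection{Vanishing of the torsion}

\begin{proposition}\label{aux}
For small $\eps$, the form $\phi$ is torsion-free.
\end{proposition}

\pf {\bf Step 1:} Let $\bar g$ be the metric which $\phi_\eps$ induces on $\{r=1\}$. By parts (i) and (ii) of Proposition \ref{app}, the metric of $\phi_\eps$ differs from $dr^2+r^2\bar g$ by $O(\min(\rho,\eps/\rho))=o(1)$. In the same way,
\[ \Ric(\bar g)-5\bar g=O\bigl(\min(\rho^{-1},\eps\rho^{-3})\bigr)=O(\eps^{1/2}\rho^{-2}).\]
On $\T$ one has $-\Delta\log\rho\geq\rho^{-2}$. So on $M_\eps$ we have $-\Delta\log\rho\geq\rho^{-2}-C\rho^{-1}$. Integration by parts gives the Hardy inequality $\|f/\rho\|\leq C(\|df\|+\|f\|)$. Bochner's formula now shows that coclosed 1-forms on $(M_\eps,\bar g)$ satisfy
\begin{equation}\label{gap}
\|d\zeta\|^2\geq(5-o(1))\|\zeta\|^2 .
\end{equation}

\step2 By \eqref{F}, $\tau(\phi)=-\pi_{14}d\xi$. The form $*\tau=-d*\phi$ is closed, and
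\[ 3*\pi_{14}d\xi=2*d\xi-d\xi\wedge\phi .\]
Therefore $d*d\xi=0$.

Since $\xi$ has weight $1$, we have $d\xi=d(r\zeta)$ for a 1-form $\zeta$ on $M_\eps$. For any 1-form $\zeta'$ on $M_\eps$, the form $*d\xi\wedge r^{-4}\zeta'$ has weight zero. Stokes' theorem on the quotient by $r\mapsto2r$ gives
\[ \int_{M_\eps}\langle d\zeta,d\zeta'\rangle-4\langle\zeta,\zeta'\rangle=o(1)\,(\|d\zeta\|+\|\zeta\|)(\|d\zeta'\|+\|\zeta'\|).\]
Write $\zeta=\zeta_1+df$ with $\zeta_1$ coclosed, and take $\zeta'=\zeta_1-df$. The left side becomes $\|d\zeta_1\|^2-4\|\zeta_1\|^2+4\|df\|^2$. By \eqref{gap}, this is at least a fixed positive multiple of $\|d\zeta\|^2+\|\zeta\|^2$. Hence $\zeta=0$ and $\tau(\phi)=0$. \epf

\subsection{The metric is a cone}

The metric $g$ of $\phi$ is Ricci-flat, has weight $2$, and is uniformly close to $dr^2+r^2\bar g$. Its completion adds one point. The distance $s$ from that point has weight $1$.

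Minimizing geodesics from the vertex stay in the smooth part, so Laplacian comparison shows that $s^{-5}$ is subharmonic in the sense of distributions. The form $*d(s^{-5})$ has weight zero. So its differential is a measure of one sign and of total mass zero on the quotient by $r\mapsto2r$. Hence $s^{-5}$ is harmonic, and $s$ is smooth. Bochner's formula for $s$ then gives $\nabla^2(s^2)=2g$.

Thus $g$ is the Riemannian cone over $M=\{s=1\}$, which is $\tilde\Gamma$-equivariantly diffeomorphic to $M_\eps$. The parallel form $\phi$ induces a $\tilde\Gamma$-invariant nearly K\"ahler structure on $M$. Its volume is comparable to that of $\bar g$, which tends to zero with $\eps$. Theorem \ref{glue} is proved. \epf

\section{The Hodge numbers}\label{hodge}

\subsection{The cohomology of $M/G$}

In Theorem \ref{glue} the group $G$ acts freely, so $M/G$ is nearly K\"ahler with fundamental group $G$. Call a component of $\Sigma$ {\bf polarized} if its stabilizer in $G$ contains no reversing element. Any other component is null-homologous in $N$.

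\begin{lemma}\label{betti}
Let $P$ be the number of $G$-orbits of polarized components. Then $h^{1,1}(M/G)=P$ if all components are null-homologous in $N$, and $h^{1,1}(M/G)=P-1$ otherwise. Moreover,
\[ h^{2,1}(M/G)=1+h^{1,1}(M/G)-\tfrac12\chi(\Sigma/G).\]
\end{lemma}

\pf We use real coefficients. The fixed set has codimension four, so the Gysin sequence gives $H^2(M)=H^2(N\setminus\Sigma)/\R c$, where $c\neq0$ is the Euler class. There is also an exact sequence
\[ 0\to H^2(N)\to H^2(N\setminus\Sigma)\to\R^{\pi_0(\Sigma)}\to H_2(N),\]
whose last map is $(n_i)\mapsto\sum n_i[\Sigma_i]$.

The group $G$ acts by $\sgn$ on both $H^2(N)$ and $\R c$. On $\R^{\pi_0(\Sigma)}$ it acts by permutations twisted by $\sgn$. So $b_2(M/G)$ is the dimension of the invariant part of the kernel of the last map. The invariant part of $\R^{\pi_0(\Sigma)}$ has dimension $P$. The last map vanishes on it exactly when all components are null-homologous.

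Finally $\chi(M)=\chi(\Sigma)$ and $b_1(M)=0$. Theorem \ref{Verb} gives the formula for $h^{2,1}$. \epf

\subsection{Adding tori}\label{add}

Suppose that $\Gamma\supset D$ and $G$ satisfy two conditions.
\begin{description}
\item[(a)] The circles of the orbit $\Gamma C$ are equal or disjoint, and each sphere in use has its centre at a distance other than $\pi/6$ from each of them.
\item[(b)] $\Gamma=G\,\Gamma_C^+$, where $\Gamma_C^+$ is the stabilizer of $C$ in $\Gamma\cap SO(4)$.
\end{description}
Take $l$ large, and divisible by $4$ and by $|\Gamma|$. By Proposition \ref{tori}, the group $\Gamma_C^+$ preserves $T_l$, while a reversing element preserving $C$ takes $T_l$ to $\iota T_l$. So $\Gamma T_l$ is an embedded, $\Gamma$-nondegenerate union of polarized tori. By (b) it is a single $G$-orbit. By (a) it misses the spheres, and also any network sufficiently close to them. Different values of $l$ give disjoint orbits, so we may add any number of them to $\Sigma$.

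These tori do not change $[\Sigma/G]$. Indeed, the stabilizer $G_l$ of $T_l$ in $G$ will act freely on $S^3$ in all our examples, so it preserves the orientation of $C$. The surface $T_l/G_l$ is homotopic to a cover of $T(C)/G_l$. The latter bounds the quotient of
\[ \{(p,v):\ p\in C,\ \langle v,\dot C\rangle\geq0\}.\]
For the same reason the tori are null-homologous in $N$.

We shall also use the class $[S]\in H_2(N/G,\Z)$ of a sphere $S^+(c)$. If $G$ contains a reversing element, then $2[S]=0$. If $\iota\in G$, then $[S]=0$, because a fibre of $N\to S^3$ maps to $N/G$ through $\R P^2$.

\subsection{Proof of Theorem \ref{main}}

For $(a,b)=(0,1)$, take the quotients of $S^3\times S^3$ by finite subgroups of the circle generated by $K$. We now assume $(a,b)\neq(0,1)$.

\medskip\noindent{\bf Case 1: $b\leq a+1$.} Put $s=a+1-b$. We choose $s$ centres and an integer $m$.
\begin{itemize}
\item If $s=0$, take no centres and $m=1$.
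\item If $6\nmid s$, take the points $e^{2\pi\qj l/m}$, with $m=s$.
\item If $s>0$ and $6\mid s$, take the points $e^{2\pi\qj l/m}$ with $m=s-2$, together with $\pm\qi$.
\end{itemize}
Let $\Gamma^+$ be generated by $D$ and $(z_1,z_2)\mapsto(e^{2\pi i/m}z_1,z_2)$. It permutes the centres, and the stabilizer of a centre fixes no non-zero tangent vector there. No two centres are at distance $\pi/3$, and each is at distance $0$ or $\pi/2$ from $C$. By Subsection \ref{spheres}, the $2s$ spheres $S^\pm(c)$ are disjoint and nondegenerate.

Take $\Gamma=\Gamma^+\times\langle\iota\rangle$ and $G=\langle\iota\rangle$. Conditions (a) and (b) hold. Add $t$ orbits of tori. Then $[\Sigma/G]=0$, so Theorem \ref{glue} applies, and Lemma \ref{betti} gives
\[ (h^{1,1},h^{2,1})=(s+t-1,\,t)\ \text{ if }s>0,\qquad (h^{1,1},h^{2,1})=(t,\,t+1)\ \text{ if }s=0 .\]
Choose $t=b$ or $t=a$ respectively.

If $a+b$ is odd, then $s$ is even. Use instead $s/2$ centres, $\Gamma=\Gamma^+$ and $G=1$. There are now $s$ spheres, half of each sign, so $[\Sigma]=0$. The same formulas hold, and $M$ is simply connected.

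\medskip
In the remaining cases $j=b-a-1$ is positive. We use Proposition \ref{net}, with a group $G\subset\Gamma$ which contains a reversing element and has $j$ orbits on $\Lambda S$. The network $\Sigma_0$ is connected, so it is not polarized. It satisfies
\[ \chi(\Sigma_0/G)=-2j,\qquad[\Sigma_0/G]=j[S].\]
After adding $a$ orbits of tori, Lemma \ref{betti} gives $h^{1,1}=a$ and $h^{2,1}=1+a+j=b$. It remains to choose $u_0$, $v_0$ and $G$ so that all hypotheses hold. We use the fact that if $v\in\pi\Q$, then all algebraic conjugates of $2\cos v$ lie in $[-2,2]$.

\medskip\noindent{\bf Case 2: $j$ is odd.} Take $u_0=4\pi/5$. Then $2\cos v_*=1-\sqrt5$, so $v_*\notin\pi\Q$. By Lemma \ref{dio} we can take $v_0=2\pi l/n$ in lowest terms, with $n=jm$ and $m$ prime to $10$. Since $n$ is odd,
\[ \Lambda=\langle[2\pi/5,0]\rangle\times\langle[0,2\pi/n]\rangle\times\langle\iota\rangle .\]

We check the hypothesis of Proposition \ref{net} using \eqref{dist}. Distinct centres are at least ${\rm const}/n$ apart. Suppose $\cos u\cos v$ is within a small multiple of $1/n$ of $1/2$.
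\begin{itemize}
\item The value $u=\pm2\pi/5$ is impossible, since $\cos(2\pi/5)<1/2$.
\item The value $u=0$ is impossible, since $\pi/3$ is at distance at least $\pi/(3n)$ from $(2\pi/n)\Z$.
\item If $u=\pm u_0$, then $v=\pm v_0$, which gives a neighbour.
\end{itemize}

Let $G$ be generated by $[2\pi/5,0]$, $[0,2\pi/m]$ and $\iota$. It has index $j$ in $\Lambda$. A map $p\mapsto qpq'$ has a fixed point only if $\Re q=\Re q'$. So $G\cap SO(4)$ acts freely on $S^3$, and $G$ acts freely on $N$.

The orbit $\Gamma C$ consists of the five disjoint circles $e^{\qi u}C$, and $G$ permutes them transitively. Their distances from the centres are multiples of $\pi/5$. As $\iota\in G$, conditions (a) and (b) hold, and $[S]=0$.

\medskip\noindent{\bf Case 3: $j$ is even.} Take $u_0=\pi/8$. Then $2\cos2v_*=2-2\sqrt2$, so $v_*\notin\pi\Q$. By Lemma \ref{dio} we can take $2v_0=\pi l/n$ in lowest terms, with $n=jm$ and $m$ odd. The non-reversing part of $\Lambda$ is
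\[ \Lambda^+=\langle[\pi/4,0],[0,\pi/n]\rangle .\]

The reversing elements of $\Lambda$ are of the form $\iota[u,v]$, where $u$ is an odd multiple of $\pi/8$ and $v\in(\pi/2n)\Z$. Since $\cos(3\pi/8)<1/2$, the product $\cos u\cos v$ is within a small multiple of $1/n$ of $1/2$ only when $[u,v]=[\pm u_0,\pm v_0]$. Distinct centres are again at least ${\rm const}/n$ apart. So Proposition \ref{net} applies.

Let $g\in\Gamma$ be conjugation by $\qi$ followed by $\gamma_+$. Then $g^2=[\pi/4,0]$. Let $G$ be generated by $g$ and $[0,\pi/m]$. Its non-reversing part is $\langle[\pi/4,0],[0,\pi/m]\rangle$, which has index $j$ in $\Lambda^+$. This part acts freely on $S^3$, because $m$ is odd. A reversing element of $G$ acts on $S^3$ by
\[ p\mapsto(e^{\qi u}\qi)\,p\,(\qi^{-1}e^{\qj v}),\]
with $u$ an odd multiple of $\pi/8$. The two factors have real parts $-\sin u\neq0$ and $0$, so there is no fixed point. Thus $G$ acts freely on $N$ and has $j$ orbits on $\Lambda S$.

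The orbit $\Gamma C$ consists of eight disjoint circles, permuted transitively by $g$. No reversing element preserves $C$. The distances from these circles to the centres are multiples of $\pi/8$. So (a) and (b) hold. Finally $j[S]=0$, because $j$ is even.

\medskip
In each case Theorem \ref{glue} gives a sequence of manifolds $M/G$ with the required Hodge numbers and with volumes tending to zero. Theorem \ref{main} is proved. \epf

\section{Appendix: approximation with congruence conditions}

The following is a form of a theorem of Hartman \cite{Ha}.

\begin{lemma}\label{dio}
Let $\xi$ be irrational, and let $j,e$ be positive integers. There are infinitely many reduced fractions $l/n$ such that $n=jm$, with $m$ prime to $e$, and
\[ |\xi-l/n|\leq4(je)^2/n^2 .\]
\end{lemma}

\pf Put $s=je$. Let $p/q$ and $p'/q'$ be consecutive convergents of $\xi$. The vectors $(p,q)$ and $(p',q')$ form a basis of $\Z^2$. So some combination $(l,n)$ of them, with coefficients between $1$ and $s$, is congruent to $(1,j)$ modulo $s$. Then $q'\leq n\leq2sq'$ and
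\[ |n\xi-l|\leq2s/q'\leq4s^2/n .\]
The greatest common divisor of $l$ and $n$ is prime to $s$. Cancelling it preserves the form of $n$ and the inequality. Since $\xi$ is irrational, infinitely many fractions arise as $q'\to\infty$. \epf

\end{document}
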